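\documentclass[10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[cm]{fullpage}
\usepackage[colorlinks=true]{hyperref}
\def\R{\mathbb{R}}
\def\cH{\mathcal{H}}
\def\cG{\mathcal{G}}
\def\cB{\mathcal{B}}
\def\cC{\mathcal{C}}
\def\eps{\varepsilon}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\title{Uniqueness and nondegeneracy of positive solutions\\
to fractional Lane-Emden equations and systems of every order $s\geq1$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the problem
\[
(-\Delta)^su=u^p\quad\text{in }B,\qquad u>0\quad\text{in }B,\qquad
u=0\quad\text{in }\R^N\setminus B,
\]
in a ball $B$ has exactly one solution, which is nondegenerate, for every real
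$s\geq1$, every dimension and every subcritical $p>1$. Uniqueness was
previously available for $s=1,2,3,4$. We obtain the same conclusions for cyclic
systems with arbitrary orders $s_i\geq1$. We also classify the finite energy
solutions of the critical system in $\R^N$. Consequently, for
$0<\lambda\leq N-2$ and all admissible Lebesgue exponents, the optimizers of the
Hardy-Littlewood-Sobolev inequality with kernel $|x|^{-\lambda}$ are unique up to
symmetries. The proofs compare one solution with the dilations of another
through the monotonicity of their quotient.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $B$ be the unit ball of $\R^N$, $N\geq1$. We study the Lane-Emden problem
\begin{equation}\label{LE}
(-\Delta)^su=u^p\quad\text{in }B,\qquad u>0\quad\text{in }B,\qquad
u=0\quad\text{in }\R^N\setminus B,
\end{equation}
where $s\geq1$ is a real number and the exponent is superlinear and subcritical,
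that is,
\begin{equation}\label{sub}
p>1,\qquad (N-2s)p<N+2s.
\end{equation}
Here $(-\Delta)^s$ is the operator with symbol $|\xi|^{2s}$, and solutions are
weak solutions in the energy space $\cH^s_0(B)$. For integer $s$, \eqref{LE} is
the polyharmonic equation with Dirichlet boundary conditions.

Finding one solution is not hard; the difficulty is to exclude a second one. For
$s=1$ this is done by shooting from the origin. For larger integers the radial
initial value problem has $s$ free parameters, and it has been analyzed only for
$s\leq4$. For the remaining orders there is no initial value problem at all. In
the range $s\in(0,1)$, De~Marchis, Ianni and Salda\~na \cite{DMIS} recently
replaced shooting with a blow-up analysis, which gives uniqueness for $p$ near
the critical exponent. We introduce a different substitute. It works for all
$s\geq1$ and involves no asymptotic regime.

\begin{theorem}\label{thm:scalar}
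Let $N\geq1$, $s\geq1$, and let $p$ satisfy \eqref{sub}. Then \eqref{LE} has
exactly one solution $u$. It is radial and decreasing, it has Morse index one,
and it is nondegenerate: the equation $(-\Delta)^s\phi=pu^{p-1}\phi$ in $B$ has
no nontrivial solution in $\cH^s_0(B)$.
\end{theorem}

The uniqueness proof does not use the variational structure. It therefore
applies to the cyclic systems
\begin{equation}\label{sys}
(-\Delta)^{s_i}u_i=u_{i+1}^{p_i}\quad\text{in }B,\qquad u_i>0\quad\text{in }B,
\qquad u_i=0\quad\text{in }\R^N\setminus B,\qquad i=1,\dots,m,
\end{equation}
where $m\geq1$ and indices are taken modulo $m$. The case $m=2$ is the
Hamiltonian Lane-Emden system.

\begin{theorem}\label{thm:system}
Let $N\geq1$, $s_i\geq1$ and $p_i>0$, with $p_1\cdots p_m\neq1$. Then
\eqref{sys} has at most one bounded solution, and its components are radial and
decreasing. If $p_i\geq1$ for all $i$, then the linearized system
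$(-\Delta)^{s_i}\phi_i=p_iu_{i+1}^{p_i-1}\phi_{i+1}$ has no nontrivial solution
with $\phi_i\in\cH^{s_i}_0(B)\cap L^\infty(B)$.
\end{theorem}

The method also settles the limit problem which arises when solutions of
Hamiltonian systems concentrate. For $2s<N$, let $I_s=(-\Delta)^{-s}$ be the
Riesz potential and consider
\begin{equation}\label{crit}
u=I_s(v^p),\quad v=I_s(u^q)\quad\text{in }\R^N,\qquad p,q>0,\qquad
\frac1{p+1}+\frac1{q+1}=\frac{N-2s}{N}.
\end{equation}
A positive solution has \emph{finite energy} if $u\in L^{q+1}(\R^N)$ and
$v\in L^{p+1}(\R^N)$. For $p=q$ there are the familiar explicit bubbles. For
general exponents no formula is available.

\begin{theorem}\label{thm:entire}
Let $1\leq s<N/2$. Then \eqref{crit} has a radial positive solution $(u,v)$ of
finite energy, and every positive solution of finite energy equals
\[
\Big(\kappa^{\frac N{q+1}}u(\kappa(\cdot-x_0)),\
\kappa^{\frac N{p+1}}v(\kappa(\cdot-x_0))\Big)
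\qquad\text{for some }\kappa>0,\ x_0\in\R^N.
\]
Moreover, if $|\phi|\leq Cu$, $|\psi|\leq Cv$ and
\begin{equation}\label{critlin}
\phi=I_s(pv^{p-1}\psi),\qquad \psi=I_s(qu^{q-1}\phi),
\end{equation}
then $(\phi,\psi)$ is a linear combination of $(\partial_ju,\partial_jv)$,
$j=1,\dots,N$, and
$\big(x\cdot\nabla u+\frac N{q+1}u,\ x\cdot\nabla v+\frac N{p+1}v\big)$.
\end{theorem}

System \eqref{crit} is the Euler-Lagrange system of the sharp
Hardy-Littlewood-Sobolev inequality
\begin{equation}\label{HLS}
\left|\iint_{\R^N\times\R^N}\frac{f(x)g(y)}{|x-y|^\lambda}\,dx\,dy\right|
\leq C_{N,\lambda,\alpha}\|f\|_\alpha\|g\|_\beta,\qquad
\alpha,\beta>1,\quad \frac1\alpha+\frac1\beta+\frac\lambda N=2.
\end{equation}
Lieb \cite{Lieb} proved that optimizers always exist, and determined them in the
conformal cases. Theorem~\ref{thm:entire} gives uniqueness without conformal
invariance.

\begin{corollary}\label{cor:HLS}
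Let $0<\lambda\leq N-2$. For all admissible $\alpha,\beta$, the optimizing pair
$(f,g)$ in \eqref{HLS} is unique up to a common translation, a common dilation,
and multiplication of $f$ and $g$ by nonzero constants.
\end{corollary}

The proofs have two main steps.
\begin{itemize}
\item[$i)$] In the variable $t=|x|^2$, the radial Green operator is a product of
two one-sided fractional integrals. For $s\geq1$ each of them preserves the
monotonicity of a quotient of two functions, and so does taking powers.
\item[$ii)$] Given two solutions $u$ and $\tilde u$, the quotient
$u(t)/\tilde u(t/\kappa)$ is decreasing for large $\kappa$. Step $i)$ shows that
this property is both open and closed in $\kappa$. We then decrease $\kappa$
until the quotient is constant.
\end{itemize}
Nondegeneracy follows from an infinitesimal version of the same argument.

We stress the limits of the method. Step $i)$ uses the log-concavity of
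$t^{s-1}$, which is lost for $s<1$. Hence we prove nothing for $0<s<1$, nor for
$N-2<\lambda<N$ in \eqref{HLS}. The questions raised in \cite{DMIS} for convex
and for symmetric domains are not answered here either.

\subsection*{Previously known results}

For $s=1$, uniqueness in the ball is due to Gidas, Ni and Nirenberg \cite{GNN};
see Dalmasso \cite{Da00} for the Hamiltonian system. The case $s=2$ was treated
in \cite{Da95,FGW}. Berchio, Gazzola and Weth \cite{BGW} proved radial symmetry
for all integer orders. The work closest to Theorems~\ref{thm:scalar} and
\ref{thm:system} is that of Cassani and Schiera \cite{CS}. They proved uniqueness
for polyharmonic Dirichlet problems up to $s=4$, and pointed out an obstruction
to their shooting argument at higher orders. To our knowledge, superlinear
uniqueness is new for every integer $s\geq5$ and every noninteger $s>1$.

For $s\in(0,1)$, uniqueness is proved in \cite{DIS} for $p$ or $s$ close to $1$,
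in \cite{FW1} for $N=1$, in \cite{FW2,DP} among solutions of Morse index one in
the ball, and in \cite{DMIS} for nearly critical $p$ in symmetric domains.

In $\R^N$, the conformally invariant equation was classified in \cite{CLO,Li};
see \cite{DDS} for nondegeneracy when $s<1$. For general $p,q$ and $s=1$,
uniqueness goes back to \cite{Wa,HV} (see \cite{GHPY} for a recent
classification) and nondegeneracy is due to \cite{FKP}. These results rely on
ordinary differential equations. Hang \cite{Ha} proved smoothness and symmetry of
finite energy solutions of \eqref{crit} in full generality, and we use his
theorem.

Several of our tools are classical. The factorization in $i)$ is a form of
Hadamard's variational formula, and is related to Copson's treatment of the
electrified disc \cite{Co}. The preservation of monotone quotients is the basic
property of totally positive kernels \cite{Ka}; such kernels were used by Albert
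\cite{Al} in the spectral theory of solitary waves. Step $ii)$ is a sliding
argument in the spirit of \cite{BN}, and the monotonicity of $-ru'/u$ already
plays a role in Kwong's work \cite{Kw}.

\medskip

Section~\ref{sec:prel} is devoted to the Green function, and
Section~\ref{sec:prop} to regularity, symmetry and decay. Step $i)$ is carried
out in Section~\ref{sec:quot}. We treat the ball in Section~\ref{sec:ball} and
the whole space in Section~\ref{sec:entire}.

\section{Notations and preliminaries}\label{sec:prel}

Throughout, $s\geq1$, $\nu:=N/2$ and $\delta(x):=1-|x|^2$. We set
\[
\cH^s_0(B):=\{u\in H^s(\R^N):u=0\text{ a.e. in }\R^N\setminus B\},\qquad
[u,\phi]_s:=\int_{\R^N}|\xi|^{2s}\,\hat u\,\overline{\hat\phi}\,d\xi.
\]
A weak solution of $(-\Delta)^su=f$ is a function $u\in\cH^s_0(B)$ with
$[u,\phi]_s=\int_Bf\phi$ for all $\phi\in\cH^s_0(B)$. The letters $c,C$ denote
positive constants which may change from line to line.

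\subsection{Boggio's formula}

For $0<L<\infty$ and $|x|^2,|y|^2<L$, let
\begin{equation}\label{boggio}
\cG_{s,L}(x,y):=\frac{\Gamma(\nu)}{4^s\pi^\nu\Gamma(s)^2}\,
\cB\Big(|x-y|^2,\frac{(L-|x|^2)(L-|y|^2)}L\Big),\qquad
\cB(\alpha,\beta):=\int_0^\beta\frac{z^{s-1}}{(\alpha+z)^\nu}\,dz.
\end{equation}
If $s<\nu$ we also allow $L=\infty$, with $\beta=\infty$; then $\cG_{s,\infty}$
is the kernel of $I_s$. We write $\cG_s:=\cG_{s,1}$ and use the same symbols for
the integral operators.

By \cite{DG} and \cite[Theorem 1.1]{AJS}, for $\psi\in C_c^\infty(B)$ the
function $\cG_s\psi$ is the weak solution of $(-\Delta)^su=\psi$. Using it as a
test function, we see that the weak solution of $(-\Delta)^su=f$ equals $\cG_sf$
whenever $f\in L^{r'}(B)$, $r\in(1,\infty)$ and
$\cH^s_0(B)\hookrightarrow L^r(B)$.

\begin{lemma}\label{lem:bounds}
Let $0<\vartheta<\min\{2s,N\}$. For $x,y\in B$, $x\neq y$,
\begin{equation}\label{bounds}
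c\,\delta(x)^s\delta(y)^s\leq\cG_s(x,y)\leq C\delta(x)^s|x-y|^{1-N},\qquad
\cG_s(x,y)\leq C|x-y|^{\vartheta-N}.
\end{equation}
\end{lemma}

\begin{proof}
Let $\alpha=|x-y|^2$ and $\beta=\delta(x)\delta(y)$. The lower bound holds since
$\alpha+z\leq5$. The last bound follows from
$(\alpha+z)^{-\nu}\leq z^{-\vartheta/2}\alpha^{\vartheta/2-\nu}$. For
$0<z\leq\beta$ we also have
\[
(\alpha+z)^{-\nu}\leq\alpha^{\frac12-\nu}(\alpha+z)^{-\frac12}
\leq\alpha^{\frac12-\nu}(\beta/z)^{\frac12}(\alpha+\beta)^{-\frac12},
\]
and $\alpha+\beta\geq(1-|x||y|)^2\geq\delta(y)^2/4$. Thus
$\cB(\alpha,\beta)\leq C|x-y|^{1-N}\delta(x)^s\delta(y)^{s-1}$.
\end{proof}

In particular, if $f$ is bounded, then $\cG_sf$ is continuous and
$|\cG_sf|\leq C\delta^s$.

\subsection{Factorization of the Green operator}

Write $x=\sqrt t\,\omega$ and $y=\sqrt\sigma\,\omega'$ with
$|\omega|=|\omega'|=1$. In \eqref{boggio} substitute
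$z=(\tau-t)(\tau-\sigma)/\tau$, where $\max\{t,\sigma\}<\tau<L$. With
$\rho=\sqrt{t\sigma}/\tau$ we have $dz=(1-\rho^2)\,d\tau$ and
$|x-y|^2+z=\tau|\omega-\rho\omega'|^2$. Hence
\[
\cG_{s,L}(x,y)=\frac{\Gamma(\nu)}{4^s\pi^\nu\Gamma(s)^2}
\int_{\max\{t,\sigma\}}^L(\tau-t)^{s-1}(\tau-\sigma)^{s-1}\tau^{1-s-\nu}
\frac{1-\rho^2}{|\omega-\rho\omega'|^N}\,d\tau.
\]
The last factor is the Poisson kernel of the Laplacian. With respect to the
normalized surface measure it multiplies spherical harmonics of degree $\ell$ by
$\rho^\ell$ (for $N=1$ only $\ell=0,1$ occur). So, if $Y$ is such a harmonic,
$\cG_{s,L}$ maps $F(t)Y(\omega)$ to $(G^{(\ell)}_LF)(t)Y(\omega)$, where
\begin{equation}\label{Kl}
\begin{aligned}
G_L^{(\ell)}F(t)&:=\int_0^LK_\ell(t,\sigma)F(\sigma)\sigma^{\nu-1}\,d\sigma,\\
K_\ell(t,\sigma)&:=c_s\int_{\max\{t,\sigma\}}^L(\tau-t)^{s-1}(\tau-\sigma)^{s-1}
\tau^{1-s-\nu}\Big(\frac{\sqrt{t\sigma}}\tau\Big)^\ell d\tau,\qquad
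c_s:=\frac1{4^s\Gamma(s)^2}.
\end{aligned}
\end{equation}
These kernels are symmetric, and $0<K_{\ell+1}<K_\ell$ on $(0,L)^2$.

From now on, \emph{radial functions are regarded as functions of $t=|x|^2$}, and
a prime denotes the derivative in $t$. For $G_L:=G_L^{(0)}$, Fubini's theorem
gives
\begin{equation}\label{fact}
G_LF(t)=c_s\int_t^L(\tau-t)^{s-1}AF(\tau)\,d\tau,
\end{equation}
where
\begin{equation}\label{A}
AF(\tau):=\tau^{1-s-\nu}\int_0^\tau(\tau-\sigma)^{s-1}F(\sigma)\sigma^{\nu-1}d\sigma
=\int_0^1(1-\theta)^{s-1}\theta^{\nu-1}F(\tau\theta)\,d\theta.
\end{equation}
Note the scaling law
\begin{equation}\label{scaling}
G_{\kappa L}\big(F(\cdot/\kappa)\big)=\kappa^s(G_LF)(\cdot/\kappa).
\end{equation}

Let $\cC_L$ be the set of bounded continuous functions $F$ on $[0,L)$ with
$G_L|F|(0)<\infty$; the last condition is automatic for $L<\infty$. If
$F\in\cC_L$, $g=AF$ and $w=G_LF$, then $w\in C^1([0,L))$ and
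\begin{equation}\label{der}
w'(t)=-c_s(s-1)\int_t^L(\tau-t)^{s-2}g(\tau)\,d\tau\quad\text{if }s>1,\qquad
w'(t)=-c_1g(t)\quad\text{if }s=1.
\end{equation}
In particular $w'<0$ on $[0,L)$ if $F>0$. If $L=1$, then $w'$ is bounded and
\begin{equation}\label{gbar}
w(t)=c_s(1-t)^s\,\bar g(t),\qquad
\bar g(t):=\int_0^1\theta^{s-1}g\big(t+\theta(1-t)\big)\,d\theta.
\end{equation}
If moreover $F>0$, then $c\leq g\leq C$, and \eqref{der}, \eqref{gbar} give
\begin{equation}\label{hopf}
-\frac{w'(t)}{w(t)}\geq\frac c{1-t}\qquad\text{for }t\in[0,1).
\end{equation}

Finally let $L=\infty$. By \eqref{Kl}, $K_0$ is homogeneous of degree $s-\nu$,
and it is nonincreasing in each variable because $s\geq1$. Therefore
\begin{equation}\label{K0}
K_0(t,\sigma)\leq C\max\{t,\sigma\}^{s-\nu},\qquad
t^{\nu-s}K_0(t,\sigma)=K_0(1,\sigma/t)\ \text{ is bounded and nondecreasing in }t.
\end{equation}

\section{Properties of positive solutions}\label{sec:prop}

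\begin{lemma}\label{lem:reg}
Assume \eqref{sub}. Then \eqref{LE} has a solution, and every solution is
bounded.
\end{lemma}

\begin{proof}
The embedding $\cH^s_0(B)\hookrightarrow L^{p+1}(B)$ is compact, so
$\int f\,\cG_sf$ attains its maximum on the unit sphere of $L^{(p+1)/p}(B)$.
Since $\cG_s>0$, we may take a maximizer $f\geq0$. Then $\cG_sf=cf^{1/p}$, and a
multiple of $\cG_sf$ solves \eqref{LE}.

Let $u=\cG_s(u^p)$ be any solution. By \eqref{sub} we can choose
$\vartheta<\min\{2s,N\}$ with $\eps:=\frac\vartheta N-\frac{p-1}{p+1}>0$. If
$u\in L^r$ with $r\geq p+1$, then \eqref{bounds} and Young's inequality give
$u\in L^{r_1}$ for every $r_1\in[r,\infty]$ with $1/r_1>1/r-\eps$. Starting from
$r=p+1$, we reach $L^\infty$ in finitely many steps.
\end{proof}

The next proof adapts the moving plane argument of \cite{BGW} to real orders, to
systems, and to exponents below one.

\begin{proposition}\label{prop:radial}
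Let $s_i\geq1$ and $p_i>0$. Every bounded solution of \eqref{sys} is radial and
decreasing.
\end{proposition}

\begin{proof}
We have $u_i=\cG_{s_i}f_i$ with $f_i=u_{i+1}^{p_i}$. By \eqref{bounds}, $u_i$ is
continuous and $c\delta^{s_i}\leq u_i\leq C\delta^{s_i}$. For $r\in(0,1)$, let
$\bar x$ be the reflection of $x$ in $\{x_1=r\}$, and put
\[
\Sigma_r:=\{x\in B:x_1>r\},\qquad J_r:=\{y\in B:y_1<r,\ \bar y\notin B\}.
\]
Note that $|J_r|>0$, and that $\delta(\bar x)\geq\delta(x)$ on $\Sigma_r$.

Let $\cG=\cG_{s_i}$ and $x,y\in\Sigma_r$. We claim that
\[
D(x,y):=\cG(\bar x,\bar y)-\cG(x,\bar y)\geq0,\qquad
E(x,y):=D(x,y)+\cG(\bar x,y)-\cG(x,y)\geq0.
\]
Indeed, $\alpha:=|x-y|^2=|\bar x-\bar y|^2\leq\alpha':=|x-\bar y|^2=|\bar x-y|^2$,
and both $\delta(x)\delta(\bar y)$ and $\delta(\bar x)\delta(y)$ lie in the
interval $I=[\delta(x)\delta(y),\delta(\bar x)\delta(\bar y)]$. Since $\cB$
decreases in its first variable and increases in the second, $D\geq0$. Moreover,
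$E$ is at least a positive multiple of
$\int_Iz^{s_i-1}[(\alpha+z)^{-\nu}-(\alpha'+z)^{-\nu}]\,dz\geq0$. The same
monotonicity of $\cB$ gives $\cG(\bar x,y)>\cG(x,y)$ for $y\in J_r$.

For $x\in\Sigma_r$ we have
\[
u_i(\bar x)-u_i(x)=\int_{\Sigma_r}D(x,y)\big(f_i(\bar y)-f_i(y)\big)dy
+\int_{\Sigma_r}E(x,y)f_i(y)\,dy
+\int_{J_r}\big(\cG(\bar x,y)-\cG(x,y)\big)f_i(y)\,dy,
\]
and so
\begin{equation}\label{mp}
u_i(x)-u_i(\bar x)<\int_{\Sigma_r}\cG(\bar x,\bar y)
\big(f_i(y)-f_i(\bar y)\big)_+\,dy.
\end{equation}
Define
\[
S_i(r):=\{x\in\Sigma_r:u_i(x)>u_i(\bar x)\},\qquad
W_i(r):=\sup_{x\in\Sigma_r}\frac{(u_i(x)-u_i(\bar x))_+}{\delta(\bar x)^{s_i}}<\infty.
\]
On $S_{i+1}(r)$, both $u_{i+1}(y)$ and $u_{i+1}(\bar y)$ are comparable to
$\delta(\bar y)^{s_{i+1}}$. Hence $f_i(y)-f_i(\bar y)\leq CW_{i+1}(r)$ there, for
any $p_i>0$. By \eqref{mp} and \eqref{bounds},
\[
W_i(r)\leq C|S_{i+1}(r)|^{1/N}W_{i+1}(r),
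\]
with $C$ independent of $r$. Thus all the sets $S_i(r)$ are empty as soon as they
all have sufficiently small measure.

Let $\Lambda$ be the set of $r\in(0,1)$ for which all $S_i(r)$ are empty. It is
closed in $(0,1)$ and contains every $r$ near $1$. If $r\in\Lambda$, then
\eqref{mp} gives $u_i(x)<u_i(\bar x)$ in $\Sigma_r$, so $|S_i(r')|\to0$ as
$r'\to r$. Hence $\Lambda$ is open, and $\Lambda=(0,1)$. Letting $r\to0$ and
varying the direction, we find that each $u_i$ is radial. It is decreasing by
\eqref{der}.
\end{proof}

For the whole space we use the following result.

\begin{theorem}[Hang \cite{Ha}]\label{thm:hang}
Let $0<2s<N$ and let $(u,v)$ be a positive solution of \eqref{crit} with finite
energy. Then $u$ and $v$ are smooth, and they are radial and decreasing about a
common point.
\end{theorem}

We always place this point at the origin. Then $u=G_\infty(v^p)$ and
$v=G_\infty(u^q)$, with $u^q,v^p\in\cC_\infty$. Exchanging $u$ and $v$ if
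necessary, \emph{we assume $q\geq p$ whenever we deal with \eqref{crit}}, and we
set
\begin{equation}\label{ab}
a:=\frac\nu{q+1}\leq b:=\frac\nu{p+1},\qquad\text{so that}\qquad
a+b=\nu-s,\quad pb=a+s,\quad qa=b+s.
\end{equation}
Observe that $pq>1$ and $q>1$.

\begin{lemma}\label{lem:decay}
Let $1\leq s<\nu$ and let $(u,v)$ be a positive solution of \eqref{crit} with
finite energy. Then $\int_0^\infty u^q\sigma^{\nu-1}d\sigma<\infty$. Moreover,
$t^{\nu-s}v(t)$ is nondecreasing and bounded.
\end{lemma}

\begin{proof}
Let $U=t^au$ and $V=t^bv$. Since $u$ is bounded, decreasing and in
$L^{q+1}(\R^N)$, the function $U$ is bounded and tends to $0$ at infinity. By
\eqref{K0},
\begin{equation}\label{UV}
V(t)\leq C\int_0^\infty\min\Big\{\Big(\frac\sigma t\Big)^a,\Big(\frac t\sigma\Big)^b\Big\}
U(\sigma)^q\frac{d\sigma}\sigma,\qquad
U(t)\leq C\int_0^\infty\min\Big\{\Big(\frac\sigma t\Big)^b,\Big(\frac t\sigma\Big)^a\Big\}
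V(\sigma)^p\frac{d\sigma}\sigma.
\end{equation}
Fix $\gamma$ with $a/q<\gamma<\min\{b,pa\}$. For $R>1$ let
$w_R(t):=\min\{\max\{t,1\},R\}^{-\gamma}$ and $M_R:=\sup U/w_R<\infty$. Since
$q>1/p$ and $U\to0$, for every $\eps>0$ there is $C_\eps$, independent of $R$,
such that
\[
U^q\leq\big(\eps M_R^{1/p}+C_\eps\big)w_R^{1/p}.
\]
We have $w_R(\sigma)\leq w_R(t)\max\{1,(t/\sigma)^\gamma\}$, $\gamma/p<a$ and
$\gamma<b$. So the two inequalities in \eqref{UV} give successively
\[
V\leq C\big(\eps M_R^{1/p}+C_\eps\big)w_R^{1/p},\qquad
M_R\leq C\big(\eps^pM_R+C_\eps^p\big),
\]
with $C$ independent of $R$ and $\eps$. Taking $\eps$ small and letting
$R\to\infty$, we get $U\leq Ct^{-\gamma}$ for $t\geq1$. As
$u^q\sigma^\nu=U^q\sigma^a$ and $\gamma q>a$, the first claim follows. The second
is then a consequence of \eqref{K0}.
\end{proof}

\section{Monotone quotients}\label{sec:quot}

The following lemma is the heart of the paper.

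\begin{lemma}\label{lem:key}
Let $0<L\leq\tilde L\leq\infty$, and let $F\in\cC_L$ and
$\tilde F\in\cC_{\tilde L}$ be positive. If $F/\tilde F$ is nonincreasing on
$[0,L)$, then
\[
\Big(\frac{G_LF}{G_{\tilde L}\tilde F}\Big)'(t)<0\qquad\text{for every }t\in[0,L),
\]
unless $L=\tilde L$ and $F/\tilde F$ is constant.
\end{lemma}

\begin{proof}
\textbf{Step 1.} We show that $R:=AF/A\tilde F$ is nonincreasing on $[0,L)$, and
that $R(\tau)=R(\tau')$ with $0<\tau<\tau'<L$ forces $F/\tilde F$ to be constant
on $[0,\tau']$.

Let $H(\sigma):=(F(\sigma)-R(\tau)\tilde F(\sigma))\sigma^{\nu-1}$. By \eqref{A},
\begin{equation}\label{zero}
\int_0^\tau(\tau-\sigma)^{s-1}H(\sigma)\,d\sigma=0.
\end{equation}
Since $F/\tilde F$ is nonincreasing, there is $\sigma_0\in(0,\tau)$ with $H\geq0$
on $(0,\sigma_0)$ and $H\leq0$ on $(\sigma_0,L)$. The function
$e(\sigma):=\big(\frac{\tau'-\sigma}{\tau-\sigma}\big)^{s-1}$ is nondecreasing on
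$(0,\tau)$, because $s\geq1$. Using \eqref{zero},
\[
\int_0^{\tau'}(\tau'-\sigma)^{s-1}H\,d\sigma
=\int_0^\tau\big(e(\sigma)-e(\sigma_0)\big)(\tau-\sigma)^{s-1}H\,d\sigma
+\int_\tau^{\tau'}(\tau'-\sigma)^{s-1}H\,d\sigma.
\]
Both terms on the right are nonpositive, so $R(\tau')\leq R(\tau)$. If equality
holds, then $H=0$ on $(\tau,\tau')$. By monotonicity $H\geq0$ on $(0,\tau)$, and
\eqref{zero} gives $H=0$ there as well.

\smallskip
\textbf{Step 2.} Extend $R$ by zero to $[L,\tilde L)$; it remains nonincreasing.
Let $w=G_LF$ and $\tilde w=G_{\tilde L}\tilde F$. Fix $t\in[0,L)$ and put
$R_0:=w(t)/\tilde w(t)>0$ and $Z:=(R-R_0)A\tilde F$. By \eqref{fact},
\begin{equation}\label{zero2}
\int_t^{\tilde L}(\tau-t)^{s-1}Z(\tau)\,d\tau=0.
\end{equation}
If $R\equiv R_0$ on $(t,\tilde L)$, then $L=\tilde L$, and $F/\tilde F$ is
constant by Step 1. Otherwise $Z(t)>0$, and there is $\tau_0\in(t,\tilde L)$ with
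$Z\geq0$ on $(t,\tau_0)$ and $Z\leq0$ on $(\tau_0,\tilde L)$. The sign of
$(w/\tilde w)'(t)$ is that of $w'(t)-R_0\tilde w'(t)$. For $s=1$ this number is
$-c_1Z(t)<0$. For $s>1$, by \eqref{der} and \eqref{zero2}, it equals
\[
-c_s(s-1)\int_t^{\tilde L}\Big(\frac1{\tau-t}-\frac1{\tau_0-t}\Big)
(\tau-t)^{s-1}Z(\tau)\,d\tau<0.\qedhere
\]
\end{proof}

For a positive $F\in\cC_L$, we define the averaging operator
\[
Q_Fh:=\frac{G_L(Fh)}{G_LF}.
\]
Applying Lemma~\ref{lem:key} to $F$ and $F(h-h(0)+1)$, we obtain its linear
version.

\begin{corollary}\label{cor:Q}
If $h$ is continuous and nondecreasing on $[0,L)$ and $Fh\in\cC_L$, then $Q_Fh$
is nondecreasing. If $h$ is not constant, then $(Q_Fh)'>0$ on $[0,L)$.
\end{corollary}

In the whole space we need to control quotients which may fail to be monotone
near infinity. We measure this failure by the positive variation. For
$h\in C^1([0,\infty))$, let
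\[
h^\uparrow(t):=\int_0^t(h')_+,\qquad P(h):=\int_0^\infty(h')_+.
\]

\begin{lemma}\label{lem:var}
Let $L=\infty$, let $F\in\cC_\infty$ be positive, and let $h\in C^1([0,\infty))$
satisfy $P(h)<\infty$. Define $h_*$ in either of the following two ways:
\begin{itemize}
\item[(i)] $h_*:=\log\big(G_\infty F/G_\infty(Fe^{-h})\big)$, assuming that
$Fe^{-h}\in\cC_\infty$;
\item[(ii)] $h_*:=Q_Fh$, assuming that $h$ is bounded.
\end{itemize}
Then $P(h_*)\leq P(h)$. If in addition $h'\leq0$ on $[0,T]$ for some $T>0$, then
\[
P(h_*)\leq\eps_F(T)P(h),\qquad
\eps_F(T):=\frac{\int_T^\infty F\sigma^{\nu-1}d\sigma}{\int_0^TF\sigma^{\nu-1}d\sigma}.
\]
\end{lemma}

\begin{proof}
Note that $h^\uparrow$ and $h^\uparrow-h$ are nondecreasing. In case (i), let
$F_1=Fe^{-h^\uparrow}$ and write
\[
h_*=\log\frac{G_\infty F}{G_\infty F_1}+\log\frac{G_\infty F_1}{G_\infty(Fe^{-h})}.
\]
By Lemma~\ref{lem:key}, the first term is nondecreasing and the second is
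nonincreasing. The first term equals $-\log Q_F(e^{-h^\uparrow})$, which lies
between $0$ and $Q_Fh^\uparrow$ by Jensen's inequality. In case (ii), write
$h_*=Q_Fh^\uparrow-Q_F(h^\uparrow-h)$ and use Corollary~\ref{cor:Q}. In both
cases
\[
P(h_*)\leq\sup Q_Fh^\uparrow\leq P(h).
\]
If $h'\leq0$ on $[0,T]$, then $h^\uparrow\leq P(h)\mathbf 1_{[T,\infty)}$. Since
$K_0(t,\cdot)$ is nonincreasing, $Q_F\mathbf 1_{[T,\infty)}\leq\eps_F(T)$.
\end{proof}

\section{Uniqueness and nondegeneracy in the ball}\label{sec:ball}

In this section $G_i$, $G_i^{(\ell)}$ and $A_i$ denote the operators of
Section~\ref{sec:prel} with $s=s_i$ and $L=1$. By
Proposition~\ref{prop:radial}, every bounded solution of \eqref{sys} is radial
and satisfies $u_i=G_i(u_{i+1}^{p_i})$.

\subsection{Sliding with dilations}

\begin{proposition}\label{prop:slide}
Let $(u_i)$ and $(\tilde u_i)$ be bounded solutions of \eqref{sys}, possibly
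equal. For every $i$ and every $\kappa>1$, the quotient
$u_i(t)/\tilde u_i(t/\kappa)$ is nonincreasing on $[0,1)$.
\end{proposition}

\begin{proof}
Since the system is cyclic, it suffices to consider $i=1$. Let
$\eta=-u_1'/u_1$ and $\tilde\eta=-\tilde u_1'/\tilde u_1$. These functions are
continuous on $[0,1)$, and $\eta\geq c/(1-t)$ by \eqref{hopf}. Let $\Lambda$ be
the set of $\kappa>1$ such that
\begin{equation}\label{order}
\eta(t)\geq\kappa^{-1}\tilde\eta(t/\kappa)\qquad\text{for all }t\in[0,1).
\end{equation}
This inequality says precisely that $u_1(t)/\tilde u_1(t/\kappa)$ is
nonincreasing. The set $\Lambda$ is closed in $(1,\infty)$. It contains all large
$\kappa$, since $\eta\geq c$ and $\tilde\eta$ is bounded on $[0,\frac12]$.

Let $\kappa\in\Lambda$. By \eqref{scaling}, $\tilde u_m(\cdot/\kappa)$ is a
positive multiple of the image of $\tilde u_1(\cdot/\kappa)^{p_m}$ under the Green
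operator of order $s_m$ with $L=\kappa$. The quotient
$u_1^{p_m}/\tilde u_1(\cdot/\kappa)^{p_m}$ is nonincreasing. So
Lemma~\ref{lem:key}, with $L=1<\tilde L=\kappa$, shows that
$u_m/\tilde u_m(\cdot/\kappa)$ has negative derivative on $[0,1)$. Repeating this
for $i=m-1,\dots,1$, we find that \eqref{order} is strict at every point of
$[0,1)$.

For $\kappa'$ near $\kappa$, the function
$\kappa'^{-1}\tilde\eta(\cdot/\kappa')$ is uniformly bounded on $[0,1]$ and
depends continuously on $\kappa'$ in the uniform norm, while $\eta(t)\to\infty$
as $t\to1$. Hence \eqref{order} persists for such $\kappa'$. Thus $\Lambda$ is
open, and $\Lambda=(1,\infty)$.
\end{proof}

\subsection{The linearized problem}

\begin{proposition}\label{prop:lin}
Let $(u_i)$ be a bounded solution of \eqref{sys} with $p_i\geq1$, and let
$0<\mu_i\leq p_i$. If $\phi_1,\dots,\phi_m$ are bounded and
\[
\phi_i=\mu_i\,\cG_{s_i}\big(u_{i+1}^{p_i-1}\phi_{i+1}\big),\qquad i=1,\dots,m,
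\]
then each $\phi_i$ is a constant multiple of $u_i$.
\end{proposition}

\begin{proof}
\textbf{Step 1: two identities.} Let $F_i=u_{i+1}^{p_i}\in C^1([0,1])$ and
$g_i=A_iF_i$. By \eqref{A}, $g_i$ is $C^1$, positive and nonincreasing on
$[0,1]$, and
\begin{equation}\label{gprime}
\tau g_i'(\tau)=A_i(\sigma F_i')(\tau),\qquad
g_i'(\tau)=\tau^{-s_i-\nu}\int_0^\tau(\tau-\sigma)^{s_i-1}F_i'(\sigma)\sigma^\nu d\sigma.
\end{equation}
Put $d_i(t):=c_{s_i}g_i(1)(1-t)^{s_i-1}$. Differentiating \eqref{fact} after the
substitution $\tau=t+z$, we get
\begin{equation}\label{uprime}
u_i'(t)=-d_i(t)+c_{s_i}\int_t^1(\tau-t)^{s_i-1}g_i'(\tau)\,d\tau.
\end{equation}
Let $\chi_i:=-\sqrt t\,u_i'$, which is positive on $(0,1)$. By \eqref{uprime},
the second formula in \eqref{gprime}, and \eqref{Kl},
\begin{equation}\label{chi}
\chi_i=p_i\,G_i^{(1)}\big(u_{i+1}^{p_i-1}\chi_{i+1}\big)+\sqrt t\,d_i.
\end{equation}
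Next multiply \eqref{uprime} by $t$, write $t=\tau-(\tau-t)$ inside the integral,
and integrate the term containing $(\tau-t)^{s_i}g_i'$ by parts. With the first
formula in \eqref{gprime}, this gives $tu_i'=-d_i+G_i(tF_i')+s_iu_i$. Setting
\[
\zeta_i:=-\frac{tu_i'}{u_i},\qquad b_i:=\frac{d_i}{u_i},\qquad
Q_ih:=\frac{G_i(F_ih)}{u_i},
\]
we can rewrite it as
\begin{equation}\label{zeta}
\zeta_i=p_i\,Q_i\zeta_{i+1}-s_i+b_i.
\end{equation}
Proposition~\ref{prop:slide} with $\tilde u_i=u_i$ shows that each $\zeta_i$ is
nondecreasing. Since $F_i\zeta_{i+1}$ is bounded, Corollary~\ref{cor:Q} and
\eqref{zeta} imply that $\zeta_i-b_i$ is nondecreasing. By \eqref{gbar},
$b_i=g_i(1)/((1-t)\bar g_i)$ with $\bar g_i$ nonincreasing. Hence
\begin{equation}\label{bprime}
b_i'\geq g_i(1)/\bar g_i(0)>0\qquad\text{on }[0,1).
\end{equation}

\smallskip
\textbf{Step 2: nonradial components.} Let $Y$ be a spherical harmonic of degree
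$\ell\geq1$, and let $\varphi_i(t):=\int\phi_i(\sqrt t\,\omega)Y(\omega)\,d\omega$.
Since $K_\ell\leq K_1$ and $\mu_i\leq p_i$,
\begin{equation}\label{nonrad}
|\varphi_i|\leq p_i\,G_i^{(1)}\big(u_{i+1}^{p_i-1}|\varphi_{i+1}|\big).
\end{equation}
By \eqref{Kl}, the right-hand side is at most
$C\int_t^1(\tau-t)^{s_i-1}\sqrt{t/\tau}\,d\tau$. So there is $C_0>0$ with
$|\varphi_i|\leq C_0\sqrt t\,d_i\leq C_0\chi_i$ for all $i$. Let $M\geq0$ be the
least constant such that $|\varphi_i|\leq M\chi_i$ for all $i$. By \eqref{nonrad}
and \eqref{chi},
\[
|\varphi_i|\leq M\big(\chi_i-\sqrt t\,d_i\big)\leq M\chi_i-\frac M{C_0}|\varphi_i|.
\]
Thus $M\leq M/(1+M/C_0)$, that is, $M=0$. Therefore all the $\phi_i$ are radial.

\smallskip
\textbf{Step 3: the radial component.} By \eqref{bounds}, the functions
$h_i:=\phi_i/u_i$ are bounded, and they satisfy $h_i=\mu_iQ_ih_{i+1}$. They are
also Lipschitz continuous. Indeed, $u_i'$ and $\phi_i'$ are bounded by
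\eqref{der}, so $u_{i+1}^{p_i-1}\phi_{i+1}$ has bounded derivative. Then
\eqref{A} and \eqref{gbar} show that $\phi_i/(1-t)^{s_i}$ is Lipschitz, and the
same holds for $u_i/(1-t)^{s_i}$, which is bounded away from zero.

By \eqref{bprime} there is $C_0>0$ such that the functions $C_0b_i\pm h_i$ are
nondecreasing. Then so are $C_0\zeta_i\pm h_i$. Let $M\geq0$ be the least
constant such that $M\zeta_i\pm h_i$ are nondecreasing for all $i$. We apply
$p_iQ_i$ to $M\zeta_{i+1}\pm h_{i+1}$. By Corollary~\ref{cor:Q} and
\eqref{zeta}, the functions
\[
M(\zeta_i-b_i)\pm\frac{p_i}{\mu_i}h_i
\]
are nondecreasing. Since $p_i/\mu_i\geq1$, taking convex combinations shows that
$M(\zeta_i-b_i)\pm h_i$ are nondecreasing too. Adding
$\frac M{C_0}(C_0b_i\pm h_i)$, we find that
$M\zeta_i\pm(1+M/C_0)h_i$ are nondecreasing. As in Step 2, this forces $M=0$. So
each $h_i$ is constant.
\end{proof}

\subsection{Proof of Theorems \ref{thm:scalar} and \ref{thm:system}}

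\begin{proof}[Proof of Theorem~\ref{thm:system}]
Symmetry is Proposition~\ref{prop:radial}. Let $(u_i)$ and $(\tilde u_i)$ be two
bounded solutions. Letting $\kappa\to1$ in Proposition~\ref{prop:slide}, we see
that $u_i/\tilde u_i$ is nonincreasing. Exchanging the two solutions, it is also
nondecreasing. So $u_i=c_i\tilde u_i$, and the equations give
$c_i=c_{i+1}^{p_i}$. Since $p_1\cdots p_m\neq1$, all $c_i$ equal $1$.

If $p_i\geq1$ and $(\phi_i)$ solves the linearized system, then
Proposition~\ref{prop:lin} gives $\phi_i=c_iu_i$. Now $c_i=p_ic_{i+1}$, and hence
all $c_i$ vanish.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:scalar}]
Existence, uniqueness and symmetry follow from Lemma~\ref{lem:reg} and
Theorem~\ref{thm:system} with $m=1$. The eigenfunctions of
$(-\Delta)^s\phi=\mu u^{p-1}\phi$ form an orthogonal basis of $\cH^s_0(B)$, and
the eigenvalues are positive. Each eigenfunction satisfies
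$\phi=\mu\cG_s(u^{p-1}\phi)$, so it is bounded by \eqref{bounds} and iteration of
Young's inequality. By Proposition~\ref{prop:lin}, an eigenfunction with
$\mu\leq p$ is a multiple of $u$, and then $\mu=1$. Hence the form
$[\phi,\phi]_s-p\int_Bu^{p-1}\phi^2$ has exactly one negative direction and no
kernel.
\end{proof}

\section{The critical system in the whole space}\label{sec:entire}

In this section $1\leq s<\nu$, $q\geq p$, $G:=G_\infty$, and $a,b$ are as in
\eqref{ab}. A finite energy solution of \eqref{crit} exists by \cite{Lieb}; see
the proof of Corollary~\ref{cor:HLS} below. We fix one such solution $(u,v)$,
centered at the origin. By Lemma~\ref{lem:decay} we can also fix $T>0$ with
\begin{equation}\label{T}
pq\,\eps_{u^q}(T)<1.
\end{equation}
The interval $[0,T]$ will play the role of the ball.

\subsection{Uniqueness}

\begin{proposition}\label{prop:entire}
Let $(\tilde u,\tilde v)$ be a positive solution of \eqref{crit} with finite
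energy, centered at the origin, and let
$\tilde u_\kappa(t):=\kappa^{-a}\tilde u(t/\kappa)$ and
$\tilde v_\kappa(t):=\kappa^{-b}\tilde v(t/\kappa)$. There is $\kappa_*>0$ such
that $(u,v)=(\tilde u_{\kappa_*},\tilde v_{\kappa_*})$, and the quotients
$u/\tilde u_\kappa$ and $v/\tilde v_\kappa$ are nonincreasing for all
$\kappa\geq\kappa_*$.
\end{proposition}

\begin{proof}
By \eqref{scaling} and \eqref{ab}, $(\tilde u_\kappa,\tilde v_\kappa)$ solves
\eqref{crit}. The functions $h_\kappa:=\log(u/\tilde u_\kappa)$ and
$j_\kappa:=\log(v/\tilde v_\kappa)$ belong to $C^1([0,\infty))$ and satisfy
\[
h_\kappa=\log\frac{G(v^p)}{G(v^pe^{-pj_\kappa})},\qquad
j_\kappa=\log\frac{G(u^q)}{G(u^qe^{-qh_\kappa})}.
\]
By Lemma~\ref{lem:decay}, on $[1,\infty)$ the function $j_\kappa$ is the
difference of two bounded monotone functions. So $P(j_\kappa)<\infty$, and
Lemma~\ref{lem:var}(i) gives $P(h_\kappa)\leq pP(j_\kappa)<\infty$. If
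$h_\kappa'\leq0$ on $[0,T]$, the same lemma gives
\[
P(h_\kappa)\leq pP(j_\kappa)\leq pq\,\eps_{u^q}(T)P(h_\kappa).
\]
In view of \eqref{T}, we have shown that
\begin{equation}\label{local}
h_\kappa'\leq0\text{ on }[0,T]\quad\Longrightarrow\quad
h_\kappa\text{ and }j_\kappa\text{ are nonincreasing on }[0,\infty).
\end{equation}

Now $h_\kappa'(t)=-\eta(t)+\kappa^{-1}\tilde\eta(t/\kappa)$, where $\eta=-u'/u$
and $\tilde\eta=-\tilde u'/\tilde u$ are continuous and positive on $[0,\infty)$.
Thus $h_\kappa'<0$ on $[0,T]$ for large $\kappa$, whereas $h_\kappa'(0)>0$ for
small $\kappa$. Let $\kappa_*>0$ be the least number such that
$h_\kappa'\leq0$ on $[0,T]$ for all $\kappa\geq\kappa_*$. By \eqref{local}, both
quotients are nonincreasing for these $\kappa$.

Suppose that $h_{\kappa_*}$ is not constant. Applying Lemma~\ref{lem:key} twice,
we get first $j_{\kappa_*}'<0$ and then $h_{\kappa_*}'<0$ on $[0,\infty)$. By
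compactness of $[0,T]$, this contradicts the minimality of $\kappa_*$. Hence
$u=c\tilde u_{\kappa_*}$ for some $c>0$. The equations give
$v=c^q\tilde v_{\kappa_*}$ and $c=c^{pq}$, so $c=1$.
\end{proof}

\subsection{Nondegeneracy}

\begin{proof}[Proof of Theorem~\ref{thm:entire}]
The classification follows from Theorem~\ref{thm:hang} and
Proposition~\ref{prop:entire}. Let $(\phi,\psi)$ solve \eqref{critlin}, with
$|\phi|\leq Cu$ and $|\psi|\leq Cv$. Both functions are continuous, and we treat
their components along spherical harmonics separately.

\smallskip
\textbf{Step 1: the dilation field.} Let $\zeta_u=-tu'/u$ and
$\zeta_v=-tv'/v$. By \eqref{K0}, $t^{\nu-s}u$ and $t^{\nu-s}v$ are nondecreasing,
so $0\leq\zeta_u,\zeta_v\leq\nu-s$. Apply Proposition~\ref{prop:entire} with
$(\tilde u,\tilde v)=(u,v)$. Evaluating at $t=0$ gives $\kappa_*=1$, and it
follows that $\zeta_u$ and $\zeta_v$ are nondecreasing. They are not constant,
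since they vanish only at $t=0$.

By homogeneity,
$u(t)=t^s\int_0^\infty K_0(1,\sigma)v(t\sigma)^p\sigma^{\nu-1}d\sigma$. We may
differentiate under the integral sign, because $\zeta_v$ is bounded and $v$ is
monotone. Doing the same for $v$ and using \eqref{ab}, we obtain
\begin{equation}\label{dil}
a-\zeta_u=p\,Q_{v^p}(b-\zeta_v),\qquad b-\zeta_v=q\,Q_{u^q}(a-\zeta_u).
\end{equation}
By Corollary~\ref{cor:Q}, $\zeta_u$ is $C^1$ and $\zeta_u'>0$ on $[0,\infty)$.

\smallskip
\textbf{Step 2: the radial component.} Suppose that $\phi$ and $\psi$ are radial.
Then $h=\phi/u$ and $j=\psi/v$ are bounded $C^1$ functions with $h=pQ_{v^p}j$ and
$j=qQ_{u^q}h$. For large $C$ we have $\psi+qCv=qG(u^q(h+C))$ with $h+C>0$. By
\eqref{K0} and Lemma~\ref{lem:decay}, $j+qC$ is therefore a quotient of two
positive, bounded, nondecreasing functions on $[1,\infty)$. So $P(j)<\infty$. Put
\[
M:=\max_{[0,T]}\frac{h'}{\zeta_u'},\qquad H:=h+M(a-\zeta_u),\qquad
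J:=j+M(b-\zeta_v).
\]
Then $H'\leq0$ on $[0,T]$, with equality at some point, and $P(J)<\infty$. By
\eqref{dil}, $H=pQ_{v^p}J$ and $J=qQ_{u^q}H$. Lemma~\ref{lem:var}(ii) gives
$P(H)<\infty$ and $P(H)\leq pq\,\eps_{u^q}(T)P(H)$, so $H$ is nonincreasing.

If $H$ were not constant, two applications of Corollary~\ref{cor:Q} would give
$H'<0$ everywhere, which is false. So $H$ is constant, $J=qH$ and $H=pqH$. Hence
$H=J=0$. This means that $(\phi,\psi)$ is a multiple of
\[
2\big((a-\zeta_u)u,\ (b-\zeta_v)v\big)
=\Big(x\cdot\nabla u+\tfrac N{q+1}u,\ x\cdot\nabla v+\tfrac N{p+1}v\Big).
\]

\smallskip
\textbf{Step 3: nonradial components.} Let $\chi_u=-\sqrt t\,u'$ and
$\chi_v=-\sqrt t\,v'$. By Step 1, $0<\chi_u\leq Cu$ and $0<\chi_v\leq Cv$ on
$(0,\infty)$. Thus we may differentiate \eqref{crit} with respect to $x_1$, which
yields
\[
\chi_u=p\,G_\infty^{(1)}(v^{p-1}\chi_v),\qquad
\chi_v=q\,G_\infty^{(1)}(u^{q-1}\chi_u).
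\]
Let $(\varphi,\xi)$ be the coefficients of $(\phi,\psi)$ along a harmonic of
degree $\ell\geq1$. They satisfy the same system with $G_\infty^{(\ell)}$ in
place of $G_\infty^{(1)}$. The integrals
\[
X:=q\int_0^\infty u^{q-1}|\varphi|\chi_u\,t^{\nu-1}dt,\qquad
X':=p\int_0^\infty v^{p-1}|\xi|\chi_v\,t^{\nu-1}dt
\]
are finite, because the energy is finite. Since $K_\ell\leq K_1$ and $K_1$ is
symmetric,
\[
X\leq pq\int_0^\infty u^{q-1}\chi_u\,G_\infty^{(\ell)}(v^{p-1}|\xi|)\,t^{\nu-1}dt
\leq pq\int_0^\infty v^{p-1}|\xi|\,G_\infty^{(1)}(u^{q-1}\chi_u)\,t^{\nu-1}dt=X'.
\]
In the same way $X'\leq X$, so both inequalities above are equalities. If
$\ell\geq2$, the second one forces $\xi=0$, and then $\varphi=0$. If $\ell=1$,
the first one shows that $\xi$ does not change sign. Subtracting a multiple of
$(\chi_u,\chi_v)$ beforehand, we can arrange that
$\int_0^\infty v^{p-1}\xi\chi_v\,t^{\nu-1}dt=0$, and then $\xi=\varphi=0$. So the
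component of degree one is a linear combination of the pairs
$(\partial_ju,\partial_jv)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:HLS}]
Let $s=(N-\lambda)/2\in[1,\nu)$, $p=1/(\alpha-1)$ and $q=1/(\beta-1)$. Then $p,q$
satisfy the relation in \eqref{crit}. An optimizing pair $(f,g)$ exists by
\cite{Lieb}. Since the kernel is positive, any optimizing pair consists of
nonnegative functions, up to constant factors. Equality in H\"older's inequality
gives $f=c_1(I_sg)^p$ and $g=c_2(I_sf)^q$. Because $pq\neq1$, we can multiply
$g^{1/q}$ and $f^{1/p}$ by positive constants so that they form a finite energy
solution of \eqref{crit}. The conclusion now follows from the classification in
Theorem~\ref{thm:entire}.
\end{proof}

\end{document}
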